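# Absence Of Topological Order In Quantum Spin Systems Of Dimension Less Than Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every gapped ground state of a finite-range quantum spin system on a lattice of Assouad dimension less than two is short-range entangled: a finite time evolution with exponentially decaying interactions maps it exactly to a product state. This covers the Sierpiński carpet, the Sierpiński gasket and every porous subset of the square lattice. We also show that a degenerate gapped ground space on $n$ sites of such a lattice cannot be locally indistinguishable beyond the scale $\log n$. Neither commutativity nor frustration freeness is assumed. In view of the toric code, two is the lower critical dimension for topological order.

## 1 Introduction

Gapped quantum spin systems in the plane can be topologically ordered, the basic example being the toric code [Kit03]. Spin chains cannot: De Roeck, Fraas and Carvalho proved that their gapped ground states are all short-range entangled [DFC25]. Fractal lattices lie between these two cases, and it is natural to ask at which dimension topological order becomes possible.

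The existing evidence points in both directions. Laughlin states with anyonic excitations have been constructed on fractals of dimension between one and two, with non-local parent Hamiltonians [MPWN20]. Braiding has also been found numerically for a local Hamiltonian on a small Sierpiński carpet [Man21]. On the other hand, Zhu, Jochym-O'Connor and Dua proved that $\mathbb Z_N$ topological order does not survive on planar fractals, and they expect the same of the other known planar orders [ZJD22]. Their argument does not exclude new kinds of order that the fractal geometry might support. Commuting Hamiltonians can be treated with the methods of [BV05, Has13]. From above, stable topological codes are known for every volume growth exponent $\beta\ge2$ [LD26].

For general gapped Hamiltonians there is an area law on trees of dimension less than two [Abr19], an area law on induced subgraphs of $\mathbb Z^2$ [OAI26], and a bound on information storage on the square lattice [CL26]. The toric code satisfies the last two, so bounds of this kind do not exclude topological order.

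Here we settle the question. On any lattice of Assouad dimension less than two, all gapped ground states lie in the trivial phase, and no gapped ground space is a topological code. The case $\Gamma=\mathbb Z$ of our first theorem is the result of [DFC25].

The proof has three steps. First, typical regions of diameter $r$ have entropy $O(r^{\alpha/2})$, where $\alpha<2$ is the dimension. We use the nested filters of [OAI26, Section 3], and Lemmas 3.1–3.3 adapt arguments from that paper; the underlying concentration of the entanglement spectrum goes back to [AHS22]. Below dimension two the filters fit inside a thin collar, and submodularity then yields a recursion with a sublinear solution.

Second, sublinear entropy implies exponential decay of correlations in trace norm. We treat the partial swap of two copies as a disorder operator, in the spirit of [Lev20]. Other routes to such decay appear in [DFC25, OAI26].

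Third, we cut the state along small necks. Unlike a chain, a fractal has cycles at all scales, so no single neck separates the system and there is no Schmidt decomposition across it. We show that a best product approximation selects a vector on the neck that cuts it nonetheless. Local implementations of partial swaps, which enter this step, were used for invertible states in [Sop24].

Section 2 fixes the setting and states the results. Sections 3, 4 and 5 carry out the three steps, and Section 6 combines them. The appendices contain a covering lemma and two consequences of Uhlmann's theorem.

## 2 Setup and main results

### 2.1 Lattices of dimension less than two

Let $\Gamma$ be a finite or countable metric space whose distinct points are at distance at least $1$. We write $B(x,r)$ for closed balls and $Y^{+r}$ for the closed $r$-neighbourhood of $Y$. A set is *$s$-separated* if its distinct points are at distance at least $s$.

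**Definition 2.1.** We say $\Gamma$ has *dimension less than two* if there are $\kappa\ge1$ and $1\le\alpha<2$ such that, for all $1\le s\le r$, an $s$-separated subset of a ball of radius $r$ has at most $\kappa(r/s)^\alpha$ points.

This says that the Assouad dimension is less than two. In particular $|B(x,r)|\le\kappa r^\alpha$ for $r\ge1$. Examples are the Sierpiński gasket and carpet lattices, with $\alpha=\log3/\log2$ and $\alpha=\log8/\log3$, and all porous subsets of $\mathbb Z^2$ [Luu98]. No embedding in the plane is required. We assume Definition 2.1 throughout.

An *$s$-chain* is a sequence of points with steps of length at most $s$. The *$s$-components* of a set are its classes under $s$-chains within the set. The following is a special case of [LR15], which we prove in Appendix A.

**Lemma 2.2.** *There is $\Lambda=\Lambda(\kappa,\alpha)\ge1$ such that for every $s\ge1$ there is a partition $\Gamma=\Gamma_1\sqcup\Gamma_2$ for which all $s$-components of $\Gamma_1$ and of $\Gamma_2$ have diameter at most $\Lambda s$.*

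### 2.2 Gapped ground states

Each site carries a Hilbert space of dimension at most $d$ with a fixed unit vector $|0\rangle$. The Hamiltonian is $\sum_xh_x$, where $h_x=h_x^*$ is supported in $B(x,R)$, $R\ge1$ and $\|h_x\|\le J$. We measure energy in units of the gap.

**Definition 2.3.** A pure state $\omega$ of the quasi-local algebra, with GNS vector $\psi\in\mathcal H$, is a *gapped ground state* if it is invariant under the dynamics and the generator $H$ on $\mathcal H$, normalised by $H\psi=0$, satisfies $H\ge1-|\psi\rangle\langle\psi|$.

For finite $\Gamma$ this means a unique ground state with gap at least $1$. For local $A$ we have
$$HA\psi=\sum_x[h_x,A]\psi.\tag{1}$$
For finite $X$ the space $\mathcal H$ factorises as $\mathcal H_X\otimes\mathcal H_{X^c}$. We write $\rho_X$ for the marginal of $\psi$ and $S(X)$ for its entropy, and $S_\phi(X)$ for the entropy in another unit vector $\phi$.

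Constants $C,c>0$ may change from line to line. They depend only on $\kappa,\alpha,d,R,J$, and never on the size of $\Gamma$.

### 2.3 Main results

**Theorem 2.4.** *Let $\omega$ be a gapped ground state. There is a continuous family of interactions $\Phi_t$, $t\in[0,1]$, with*
$$\sup_{t,x}\sum_{Z\ni x}\|\Phi_t(Z)\|\,e^{c\operatorname{diam}Z}\le C,\tag{2}$$
*whose time evolution maps $\omega$ to the product state $\bigotimes_x|0\rangle$.*

**Theorem 2.5.** *There is a constant $C$ with the following property. Let $|\Gamma|=n\ge2$, and let $P$ be the spectral projection of $H$ onto a group of lowest eigenvalues, separated from the rest of the spectrum by a gap of at least $1$. Suppose that for every $O$ supported in a ball of radius $C\log n$ there is $z\in\mathbb C$ with*
$$\|POP-zP\|\le e^{-C\log^2n}\|O\|.$$
*Then $P$ has rank one.*

In particular, a gapped ground space that encodes a qubit has code distance $O(\log^\alpha n)$. This excludes topological order in the sense of [ZJD22].

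**Corollary 2.6.** *Let $\omega$ be a gapped ground state.*

1. *Every finite $X$ obeys the area law $S(X)\le C\sum_{x\in X}e^{-c\operatorname{dist}(x,X^c)}$.*
2. *If $|\Gamma|=n$ and $0<\epsilon\le1/2$, then $\psi$ is within $\epsilon$ of a state prepared from $\bigotimes_x|0\rangle$ by two layers of gates of diameter at most $C\log(n/\epsilon)$.*

The threshold is optimal. The square lattice satisfies the inequality of Definition 2.1 with $\alpha=2$, and the toric code violates the conclusions of both theorems [Kit03, BHV06].

## 3 Sublinear entanglement entropy

This section and the next treat both theorems at once. We assume that $H\ge0$, that $H\psi=0$ for a unit vector $\psi$ with state $\omega$, and that $P$ is a spectral projection of $H$ with $P\psi=\psi$. We further assume that, for some $L\in[3,\infty]$,
$$H(1-P)\ge1-P,\qquad\|HP\|\le e^{-L^2},\qquad\|POP-\omega(O)P\|\le e^{-L^2}\|O\|\tag{G}$$
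for all $O$ supported in a ball of radius $L$. A gapped ground state satisfies (G) with $P=|\psi\rangle\langle\psi|$ and $L=\infty$.

### 3.1 Entropy of low energy states

**Lemma 3.1.** *Let $\rho$ be the marginal of a unit vector $\phi$ on a finite set, and let $K=\log(\rho+\varepsilon)$ with $\varepsilon>0$. For $|t|\le1/2$ and every $x$,*
$$\big|\operatorname{Re}\langle\phi,e^{tK}h_xe^{-tK}\phi\rangle-\langle\phi,h_x\phi\rangle\big|\le Ct^2.$$

*Proof.* Write $\phi=\sum_i\sqrt{\lambda_i}\,e_i\otimes f_i$ with $\lambda_i>0$. Put $h_{ik}=\langle e_i\otimes f_i,h_x\,e_k\otimes f_k\rangle$ and $y_{ik}=\log(\lambda_i/\lambda_k)$. The matrix $(h_{ik})$ is Hermitian, and the corresponding eigenvalues of $K$ differ by at most $|y_{ik}|$. Since $\cosh(ty)-1\le4t^2\cosh(y/2)$, the left-hand side is at most
$$\sum_{i,k}\sqrt{\lambda_i\lambda_k}\,\big(\cosh(ty_{ik})-1\big)|h_{ik}|\le2t^2\sum_{i,k}(\lambda_i+\lambda_k)|h_{ik}|.$$
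Across the cut, $h_x$ is a sum of at most $C$ products $A\otimes B$ with $\|A\|\|B\|\le J$. By Cauchy–Schwarz, $\sum_k|A_{ik}||B_{ik}|\le\|A\|\|B\|$. Hence $\sum_k|h_{ik}|\le C$, which gives the claim. ∎

**Lemma 3.2.** *Let $X$ lie in a ball of radius $r\in[1,L]$. If $\phi$ is a unit vector with $\langle\phi,H\phi\rangle\le10^{-4}$, then $S_\phi(X)\ge\frac12S(X)-Cr^{\alpha/2}$.*

*Proof.* Let $K=-\log(\rho_X+\varepsilon)$ with $\varepsilon=1/\dim\mathcal H_X$. Then $\|K\|\le Cr^\alpha$ and $\omega(K)\ge S(X)-1$. At most $Cr^\alpha$ terms $h_x$ meet $X$, so (1) and Lemma 3.1 give
$$|\operatorname{Re}\langle e^{tK}\psi,He^{-tK}\psi\rangle|\le Cr^\alpha t^2.$$
Expanding at $t=0$ yields $\langle K\psi,HK\psi\rangle\le Cr^\alpha$. By (G), the variance of $K$ is at most $Cr^\alpha+e^{-2L^2}\|K\|^2\le Cr^\alpha$.

By Chebyshev's inequality we can choose $m=S(X)-Cr^{\alpha/2}$ so that the eigenvalues of $\rho_X$ that are at least $e^{-m-3}$ have total weight at most $1/10$. Let $Q$ project onto the eigenvalues that are at least $e^{-m}$ of the marginal of $\phi$. Its rank is at most $e^m$, so $\omega(Q)\le1/10+e^{-3}$.

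Since $\|(1-P)\phi\|\le1/100$, assumption (G) gives $\langle\phi,Q\phi\rangle\le\omega(Q)+1/10\le1/2$. Thus at least half of the weight of the marginal of $\phi$ lies on eigenvalues below $e^{-m}$, and $S_\phi(X)\ge m/2$. ∎

### 3.2 Nested filters

A term $h_x$ *crosses* $X$ if $B(x,R)$ meets both $X$ and $X^c$.

**Lemma 3.3.** *There is a constant $C_1\ge4$ with the following property. Let $X\subset X_1\subset\dots\subset X_M$ lie in a ball of radius $r\in[1,L]$. Suppose that $M\ge C_1r^{\alpha/2}$ and that each term crosses at most one of $X_1,\dots,X_M$. Then*
$$\frac1M\sum_jS(X_j)\le\frac12S(X)+\frac2M\sum_jS(X_j\setminus X)+Cr^{\alpha/2}.$$

*Proof.* Put $a=4/M$. For a unit vector $\chi$, let $\mathcal N(\chi)$ be the maximum of $\|G_M\cdots G_1\chi\|$ over operators $G_j$ on $X_j$ with $\operatorname{Tr}|G_j|^{2/a}\le1$. A unitary on $X_j$ can be moved to the far left, at the price of conjugating the later factors. By polar decomposition, the maximum is therefore attained at $G_j=\sigma_j^{a/2}$ for density matrices $\sigma_j$. We bound $\mathcal N(\psi)$ from both sides, using complex interpolation as in [SBT17].

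*Lower bound.* For invertible $\sigma_j$ consider
$$k(z)=\langle\chi,\sigma_M^{za/2}\cdots\sigma_1^{za/2}\chi\rangle.$$
We have $|k|\le1$ on $\operatorname{Re}z=0$ and $|k|\le\mathcal N(\chi)$ on $\operatorname{Re}z=1$. The three-lines theorem and $k(0)=1$ give $\operatorname{Re}k'(0)\le\log\mathcal N(\chi)$. Letting $\sigma_j$ tend to the marginals of $\chi$, we get
$$2\log\mathcal N(\chi)\ge-a\sum_jS_\chi(X_j).$$

Write $\rho_X=\sum_ip_i\Pi_i$ with $p_i>0$ and orthogonal rank one projections $\Pi_i$. Put $\chi_i=\Pi_i\psi/\sqrt{p_i}$. Absorbing $\Pi_i$ into $G_1$ shows that $\mathcal N(\psi)\ge\sqrt{p_i}\,\mathcal N(\chi_i)$. Moreover, $S_{\chi_i}(X_j)=S_{\chi_i}(X_j\setminus X)$. Averaging over $i$ and using concavity of the entropy gives
$$2\log\mathcal N(\psi)\ge-S(X)-a\sum_jS(X_j\setminus X).\tag{3}$$

*Optimal filters.* Fix $\varepsilon>0$. Choose invertible density matrices $\sigma_j$ that maximise
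$$2\log\|G_M\cdots G_1\psi\|+a\varepsilon\sum_j\log\det\sigma_j,\qquad G_j=\sigma_j^{a/2}.$$
A maximiser exists because the first term is nonpositive and the second tends to $-\infty$ at the boundary. Write $G_M\cdots G_1\psi=\mathcal N_\varepsilon\phi$ with $\mathcal N_\varepsilon>0$ and $\|\phi\|=1$. Since the second term is nonpositive, comparison with any fixed invertible choice shows that $\mathcal N_\varepsilon\to\mathcal N(\psi)$ as $\varepsilon\to0$.

Let $\rho_j$ be the marginal of $\phi$ on $X_j$, and put $G_{>j}=G_M\cdots G_{j+1}$. We show by descending induction that $\sigma_j$ is proportional to $\rho_j+\varepsilon$. If this holds for all indices above $j$, cyclicity of the trace removes the filters one at a time, so that
$$\langle\phi,G_{>j}OG_{>j}^{-1}\phi\rangle=\langle\phi,O\phi\rangle\quad\text{for }O\text{ supported in }X_{j+1}.\tag{4}$$
For $j=M$ this holds trivially for all $O$.

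The variation of the first term under a change $\dot G_j$ is therefore $2\operatorname{Re}\operatorname{Tr}(\rho_j\dot G_jG_j^{-1})$. Taking $\dot G_j=[B,G_j]$ for all anti-Hermitian $B$ shows that $G_j^{-1}\rho_jG_j$ is Hermitian. Hence $\rho_j$ commutes with $\sigma_j$. Let $\lambda_i$ and $s_i$ be their eigenvalues in a joint eigenbasis. Varying the $s_i$ gives $\sum_i(\lambda_i+\varepsilon)\dot s_i/s_i=0$ whenever $\sum_i\dot s_i=0$. This completes the induction.

*Energy of $\phi$.* With $G=G_M\cdots G_1$, equation (1) gives
$$\langle\phi,H\phi\rangle=\sum_x\operatorname{Re}\langle\phi,(h_x-Gh_xG^{-1})\phi\rangle.$$
A term that crosses no $X_j$ contributes zero, by (4). A term that crosses $X_j$ is disjoint from the earlier sets and contained in the later ones. By (4), its contribution is $\operatorname{Re}\langle\phi,(h_x-G_jh_xG_j^{-1})\phi\rangle$, which is at most $Ca^2$ by Lemma 3.1. Hence $\langle\phi,H\phi\rangle\le Cr^\alpha/M^2\le10^{-4}$ if $C_1$ is large.

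*Upper bound.* Now let $k(z)=\langle\phi,\sigma_M^{za/2}\cdots\sigma_1^{za/2}\psi\rangle$. Conjugation preserves determinants, so maximality gives $|k|\le\mathcal N_\varepsilon=k(1)$ on $\operatorname{Re}z=1$. Also $|k|\le1$ on $\operatorname{Re}z=0$. Thus $|k(x)|\le\mathcal N_\varepsilon^x$ on $[0,1]$, with equality at $x=1$. Differentiating there, and using (4), Klein's inequality and Lemma 3.2, we find
$$2\log\mathcal N_\varepsilon\le a\sum_j\operatorname{Tr}\rho_j\log\sigma_j\le-a\sum_jS_\phi(X_j)\le-\frac a2\sum_jS(X_j)+Cr^{\alpha/2}.$$
Let $\varepsilon\to0$ and compare with (3). ∎

### 3.3 The entropy of level sets

For a finitely supported function $f\ge0$ put
$$\hat S(f)=\int_0^\infty S(\{f>u\})\,du.$$
Strong subadditivity says that $S$ is submodular. Its Lovász extension $\hat S$ is therefore positively homogeneous and subadditive [Lov83].

**Proposition 3.4.** *Let $1\le r\le L$. If $f:\Gamma\to[0,r]$ is $1$-Lipschitz and supported in a ball of radius $r$, then $\hat S(f)\le Cr^{1+\alpha/2}$.*

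*Proof.* Let $E(r)$ be the supremum of $\hat S(f)$ over such $f$. Trivially $E(r)\le Cr^{1+\alpha}$. Put $M=\lceil C_1r^{\alpha/2}\rceil$ and $\ell=3RM$, and assume that $r$ is so large that $4\ell\le r$.

Let $\mathcal Z$ be a maximal $\ell$-separated subset of $\Gamma$. Normalising the functions $(2\ell-\operatorname{dist}(\cdot,z))_+$, $z\in\mathcal Z$, gives a $C/\ell$-Lipschitz partition of unity. By subadditivity, every finitely supported $1$-Lipschitz function $g:\Gamma\to[0,\ell]$ satisfies
$$\hat S(g)\le CE(2\ell)\;\#\{z\in\mathcal Z:B(z,2\ell)\text{ meets }\operatorname{supp}g\}.\tag{5}$$

Fix $f$, and write $X_u=\{f>u\}$ and $I_k=[k\ell,(k+1)\ell)$. Apply Lemma 3.3 with $X=X_v$, $v\in I_{k+1}$, and with the $M$ sets $X_u$ at levels $u=k\ell+\theta+3Rj$, where $0\le j<M$ and $\theta\in[0,3R)$. Each term crosses at most one of these sets. Averaging over $\theta$ and $v$ gives
$$\int_{I_k}S(X_u)\,du\le\frac12\int_{I_{k+1}}S(X_v)\,dv+\frac2\ell\int_{I_k}\int_{I_{k+1}}S(\{u<f\le v\})\,dv\,du+C\ell r^{\alpha/2}.\tag{6}$$

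Let $g_w=\min\{f-k\ell,\,w-f,\,\ell\}_+$. For $0\le y<\ell$ we have $\{g_w>y\}=\{k\ell+y<f<w-y\}$. Substituting $u=k\ell+y$ and $v=w-y$ bounds the double integral in (6) by
$$\int_{(k+1)\ell}^{(k+3)\ell}\hat S(g_w)\,dw.$$
These functions $g_w$ are supported in the slab $\{k\ell<f<(k+3)\ell\}$. Each ball $B(z,2\ell)$ meets at most $8$ slabs, and at most $C(r/\ell)^\alpha$ of the balls meet any slab. We use (5), sum (6) over $0\le k\le r/\ell$, and absorb the first term on the right. This yields
$$E(r)\le C(r/\ell)^\alpha E(2\ell)+Cr^{1+\alpha/2}.$$

Suppose that $E(r')\le B\,r'^{\,1+\alpha/2}$ for $1\le r'\le r/2$. Since $\ell\le Cr^{\alpha/2}$, the first term is at most
$$CB\,r^\alpha\ell^{1-\alpha/2}\le CB\,r^{1+\alpha/2}\,r^{-(1-\alpha/2)^2}.$$
For $r$ above a constant independent of $B$, this is at most $\frac B2r^{1+\alpha/2}$. For $B$ large, the claim follows by induction over dyadic ranges of $r$. ∎

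## 4 Decoupling

We now convert the entropy bound into decay of correlations in trace norm.

**Definition 4.1.** A finite set $Y$ is *$(\ell,\delta)$-decoupled* in a pure state if
$$\|\rho_{Y\cup O}-\rho_Y\otimes\rho_O\|_1\le\delta,\qquad O=\Gamma\setminus Y^{+\ell}.$$
Any auxiliary system is counted as part of $O$.

By Kaplansky's density theorem, it suffices to test this inequality on local observables. We write $F_X$ for the unitary that swaps the two copies of a finite set $X$ in a doubled system, and $\psi^2$ for $\psi\otimes\psi$. Recall that $\langle\psi^2,F_X\psi^2\rangle=\operatorname{Tr}\rho_X^2$.

**Proposition 4.2.** *Assume (G) and fix $\Lambda'\ge1$. There are constants $C,c$, depending also on $\Lambda'$, such that the following holds. Let $\mathcal R$ be an auxiliary system, let $\Psi\in P\mathcal H\otimes\mathcal R$ be a unit vector, and let $1\le\ell\le cL$. Then every set $Y$ of diameter at most $\Lambda'\ell$ is $(\ell,Ce^{-c\ell})$-decoupled in $\Psi$.*

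*Proof.* Apply Proposition 3.4 to $(\ell-\operatorname{dist}(\cdot,Y))_+$. We find $u\in[\ell/3,2\ell/3]$ such that $X=\{\operatorname{dist}(\cdot,Y)<u\}$ has $S(X)\le C\ell^{\alpha/2}$. By Jensen's inequality,
$$q:=\operatorname{Tr}\rho_X^2\ge e^{-S(X)}\ge e^{-C\ell^{\alpha/2}}.\tag{7}$$

Put $F=F_X$, $H_2=H\otimes1+1\otimes H$ and $P_2=P\otimes P$. The operator $V=FH_2F-H_2$ involves only the at most $C\ell^\alpha$ terms that cross $X$. These lie at distance at least $\ell/3-2R$ from $Y\cup O$. We have
$$e^{itH_2}Fe^{-itH_2}=U(t)F,\qquad U'(t)=-i\,e^{itH_2}Ve^{-itH_2}\,U(t),\qquad U(0)=1.$$

We use the Lieb–Robinson bound in the following form [HK06, NSY19]. There is a constant $v$ such that, if $A$ has support of bounded size and $B$ is supported at distance $D$ from it, then $\|[A(t),B]\|\le C\|A\|\|B\|e^{v|t|-D}$. Here $B$ may also act on auxiliary systems. For $Z'$ of norm at most $1$ acting on the two copies of $Y\cup O$, it follows that
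$$\|[U(t),Z']\|\le C\ell^\alpha e^{v|t|-\ell/3}.\tag{8}$$

Let $\tilde F$ be the average of $U(t)F$ over a centred Gaussian $t$ of variance $\tau^2=\ell/(4v^2)$. It is self-adjoint. By (G),
$$\tilde FP_2=e^{-\tau^2H_2^2/2}FP_2+O(\tau e^{-L^2})=P_2FP_2+O(e^{-c\ell}).$$
Expanding $F=\sum_{a,b}e_{ab}\otimes e_{ba}$ in matrix units, (G) also gives
$$P_2FP_2=qP_2+O(d^{2|X|}e^{-L^2}).$$
As $|X|\le C\ell^2$ and $\ell\le cL$, we conclude that $\|\tilde F\Psi^2-q\Psi^2\|\le Ce^{-c\ell}$.

Let $Z$ be a local observable of norm at most $1$ on $Y\cup O$ in the first copy. Then $Z'=FZF$ acts on $Y$ in the second copy and on $O$ in the first. In the vector $\Psi^2$, the expectations of $Z$ and $Z'$ are therefore those of $Z$ in $\rho_{Y\cup O}$ and in $\rho_Y\otimes\rho_O$, with marginals taken in $\Psi$.

Since $FZ=Z'F$, the operator $\tilde FZ-Z'\tilde F$ is the Gaussian average of $[U(t),Z']F$. By (8), its norm is at most $C\ell^\alpha e^{\ell/8-\ell/3}$. Taking its expectation in $\Psi^2$ gives
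$$q\,|\langle Z\rangle-\langle Z'\rangle|\le Ce^{-c\ell}.$$
The claim follows from (7), because $\alpha/2<1$. ∎

## 5 Disentangling at a fixed scale

In this section $\omega$ is an arbitrary pure state with GNS vector $\psi$; no Hamiltonian is involved. Put
$$\Lambda_1=60\Lambda+40,\qquad p(\omega)=\sup_x\big(1-\omega(|0\rangle\langle0|_x)\big).$$

**Proposition 5.1.** *Let $\ell,s\ge1$ and $0<\delta\le1$. Suppose that*

*(a) every set of diameter at most $\Lambda_1\ell$ is $(\ell,\delta)$-decoupled;*

*(b) $\hat S(g)\le s\ell$ for every $1$-Lipschitz $g:\Gamma\to[0,20\ell]$ whose support has diameter at most $\Lambda_1\ell$.*

*Then a circuit of two layers maps $\omega$ to a state $\omega'$ with $p(\omega')\le\epsilon:=Ce^{Cs}\delta^c$. Each layer consists of gates $e^{iK}$ with disjoint supports of diameter at most $\Lambda_1\ell$, and*
$$\|K\|\le C\min\big\{1,(\ell^2p(\omega)+\epsilon)^{1/2}\big\}.$$

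Throughout the proof, $\approx$ denotes equality up to an error $Ce^{Cs}\delta^c$. Vectors are compared in norm and up to a phase, and density matrices in trace norm. We use $\approx$ a bounded number of times and divide only by numbers of size at least $e^{-Cs}$. We may assume the errors are small, since otherwise the empty circuit suffices.

We will use the following fact twice.

**(P)** If the density matrix of a unit vector is $\approx\bigotimes_i\tau_i$, then each $\tau_i$ has an eigenvalue $\approx1$, and the vector is $\approx$ a product vector.

Indeed, the largest eigenvalue of $\bigotimes_i\tau_i$ is then $\approx1$, and it has a product eigenvector.

### 5.1 Clusters and necks

Take the partition of Lemma 2.2 at scale $60\ell$, and put
$$f=\min\{\operatorname{dist}(\cdot,\Gamma_1)/\ell,\,20\}.$$
We call the $20\ell$-components of $\{f<20\}$ *red clusters*, those of $\{f>0\}=\Gamma_2$ *blue clusters*, and those of $\{0<f<20\}$ *necks*.

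A $20\ell$-chain in $\{f<20\}$ stays within $20\ell$ of a $60\ell$-chain in $\Gamma_1$. Hence all clusters have diameter at most $\Lambda_1\ell$. Each neck lies in one cluster of each colour. Distinct necks are more than $20\ell$ apart, so a cluster contains at most $C$ necks. By (a), the marginal on the union of these necks is $\approx$ the product of their marginals.

For a red cluster $\Omega$ and a neck $N$ write
$$\Omega_u=\Omega\cap\{f\le u\},\qquad N(u,v]=N\cap\{u<f\le v\}.$$
Fix $\Omega$ until the end of Section 5.3. Products over $N$ run over the necks in $\Omega$.

Apply (b) to the functions $\ell(20-f)1_\Omega$ and $\ell(3-|f-10|)_+1_N$. We find $t\in(2,3)$ such that, with $a=10-t$ and $b=10+t$, the sets
$$A=\Omega_a,\qquad B_N=N(a,b]$$
satisfy
$$S(A)+\sum_NS(B_N)\le Cs.\tag{9}$$

### 5.2 The swap acts only on the necks

**Lemma 5.2.** *For $u\in\{5,10,15\}$ there are contractions $T_{N,u}$ on two copies of $N(u-2,u+2]$ such that $F_{\Omega_u}\psi^2\approx\prod_NT_{N,u}\psi^2$.*

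*Proof.* Put $\phi=F_{\Omega_u}\psi^2$ and $Y_N=N(u-1,u+1]$. The complement of $\bigcup_NY_N$ consists of $\Omega_{u-1}$ and $\Gamma\setminus\Omega_{u+1}$. By (a), the marginal of $\psi$ there is $\approx$ a product over these two sets. Two copies of such a product are invariant under $F_{\Omega_{u-1}}$. Uhlmann's theorem therefore gives a unitary $U$ on two copies of $\bigcup_NY_N$ with $\phi\approx U\psi^2$.

Apply Lemma B.1 to $\psi^2$ and each $Y_N$. We obtain isometries $V_N$ and purifications $\chi_N$. Put $V=\prod_NV_N$ and $\chi=\bigotimes_N\chi_N$. Each projection $|\chi_N\rangle\langle\chi_N|$ approximately fixes $V\psi^2$, so $V\psi^2\approx\chi\otimes\zeta$ for some unit vector $\zeta$. The operators $U$ and $V$ act on disjoint systems, whence $V\phi\approx U\chi\otimes\zeta$.

Since $F_{\Omega_u}$ is a product of on-site unitaries, the marginal of $\phi$ on the necks is $\approx$ a product over $N$. The same is then true of $U\chi$. By (P), $U\chi\approx\bigotimes_N\xi_N$ for unit vectors $\xi_N$.

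Set $T_{N,u}=V_N^*(|\xi_N\rangle\langle\chi_N|\otimes1)V_N$. Then
$$\prod_NT_{N,u}\psi^2\approx V^*(U\chi\otimes\zeta)\approx V^*V\phi=\phi.\qquad∎$$

Define $W_N=F_{N(a,10]}T_{N,10}$. This is a contraction on two copies of $B_N$, and Lemma 5.2 gives
$$F_A\psi^2\approx\prod_NW_N\psi^2.\tag{10}$$
In particular $\|W_N\psi^2\|\approx1$, and therefore $W_N^*W_N\psi^2\approx\psi^2$.

**Lemma 5.3.** *Fix $N$, and let $D=\Gamma\setminus(A\cup B_N)$. There are contractions $W_A$ and $W_D$, on two copies of $A$ and of $D$ respectively, such that*
$$W_N\psi^2\approx W_A\psi^2,\qquad F_{B_N}W_N\psi^2\approx W_D\psi^2.$$

*Proof.* Let $(u,v)$ be $(5,10)$ or $(10,15)$. Since $F_{\Omega_v}=F_{\Omega_u}\prod_NF_{N(u,v]}$, Lemma 5.2 gives
$$\prod_NF_{N(u,v]}T_{N,u}\psi^2\approx\prod_NT_{N,v}\psi^2.$$
Both sides have norm $\approx1$. Their inner product factorises approximately over the necks, into factors of modulus at most $1$. Each factor thus has modulus $\approx1$, and so
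$$F_{N(u,v]}T_{N,u}\psi^2\approx T_{N,v}\psi^2$$
for each $N$ separately.

The claim follows with $W_A=F_{N(5,a]}T_{N,5}$ and $W_D=F_{N(b,15]}T_{N,15}$. These are supported in $N(3,a]\subset A$ and in $N(b,17]\subset D$. ∎

### 5.3 Cutting a neck

One may think of $W_N$ as swapping the part of $B_N$ that is entangled with $A$. The next lemma finds a vector in which that part is not entangled with the rest of $B_N$.

**Lemma 5.4.** *There is a unit vector $m_N\in\mathcal H_{B_N}$ with $W_N(m_N\otimes m_N)\approx m_N\otimes m_N$. The projection $Q_N=|m_N\rangle\langle m_N|$ satisfies*
$$\omega(Q_N)\ge\max\{e^{-Cs},\,1-C\ell^2p(\omega)\}.$$

*Proof.* We drop the index $N$. Choose unit vectors $x\in\mathcal H_A$, $m\in\mathcal H_B$ and $y\in\mathcal H_D$ that maximise $\mu=|\langle x\otimes m\otimes y,\psi\rangle|$, with phases chosen to make the inner product positive. A maximiser exists because $A$ and $B$ are finite.

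Measuring $A$ and $B$ in eigenbases of their marginals gives a distribution of entropy at most $S(A)+S(B)$. Some outcome then has probability at least $e^{-S(A)-S(B)}$, so $\mu^2\ge e^{-Cs}$ by (9). The trial vector $|0\rangle$ on $A\cup B$ gives $\mu^2\ge1-C\ell^2p(\omega)$. Since $\omega(Q)\ge\mu^2$, the second claim follows.

We write $\langle m\otimes y|\psi\in\mathcal H_A$ for a partial inner product, and similarly for the others. By maximality,
$$\langle m\otimes y|\psi=\mu x,\qquad\langle x\otimes y|\psi=\mu m,\qquad\langle x\otimes m|\psi=\mu y.$$
For $h\in\mathcal H_B$ put $x_h=\mu^{-1}\langle h\otimes y|\psi$ and $y_h=\mu^{-1}\langle x\otimes h|\psi$. Define operators $G,G'$ on $\mathcal H_B$ by
$$\langle h,Gh\rangle=\|x_h\|^2,\qquad\langle h,G'h\rangle=\|y_h\|^2.$$
Maximality gives $0\le G,G'\le1$ and $Gm=G'm=m$.

Let $h\perp m$. Then $x_h\perp x$ and $y_h\perp y$. For real $\varepsilon$, the vector $(x+\varepsilon x_h)\otimes(m+\varepsilon h)\otimes(y+\varepsilon y_h)$ has overlap
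$$\mu\big[1+\varepsilon^2(\|x_h\|^2+\|y_h\|^2+\nu_h)+O(\varepsilon^3)\big]$$
with $\psi$, where $\nu_h=\mu^{-1}\langle x_h\otimes m\otimes y_h,\psi\rangle$. Its norm is
$$1+\tfrac{\varepsilon^2}2\big(\|x_h\|^2+\|h\|^2+\|y_h\|^2\big)+O(\varepsilon^4).$$
Maximality therefore gives $\|x_h\|^2+\|y_h\|^2+2\operatorname{Re}\nu_h\le\|h\|^2$. Replacing $h$ by $ih$ reverses the sign of $\nu_h$. Hence $G+G'\le1$ on $m^\perp$, that is,
$$G+G'\le1+Q.\tag{11}$$

Put $w=W(m\otimes m)$. Contracting $W^*W\psi^2\approx\psi^2$ with $x^2\otimes y^2$ shows that $\|w\|\approx1$. By Lemma 5.3,
$$\mu^2\|w\|^2=|\langle x^2\otimes w\otimes y^2,W\psi^2\rangle|\approx|\langle W_A^*x^2\otimes w\otimes y^2,\psi^2\rangle|\le\mu^2\langle w,(G\otimes G)w\rangle^{1/2}.$$
So $\langle w,(G\otimes G)w\rangle\approx1$. The same computation with $F_Bw$ and $W_D$ gives $\langle w,(G'\otimes G')w\rangle\approx1$, since $F_B$ commutes with $G'\otimes G'$.

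In each copy, both $G$ and $G'$ thus have expectation $\approx1$ in $w$. By (11), so does $Q$. Hence $w\approx m\otimes m$. ∎

### 5.4 Proof of Proposition 5.1

Carry out the construction above for every red cluster. For each neck put $\hat Q_N=\omega(Q_N)^{-1/2}Q_N$. Lemma B.2 gives a gate $U_N=e^{iK_N}$, supported in $N(6,14]$, with
$$U_N\psi\approx\hat Q_N\psi,\qquad\|K_N\|\le C\min\{1,(\ell^2p(\omega))^{1/2}\}.$$
These gates form the first layer. Call the resulting state $\omega''$.

The *red tiles* are the sets $\Omega_b=A\cup\bigcup_NB_N$, one for each red cluster. A *blue tile* is what remains of a blue cluster after removing all red tiles. The tiles partition $\Gamma$. We claim that the marginal of $\omega''$ on each tile is $\approx$ pure.

*Red tiles.* Only the gates of necks in $\Omega$ meet $\Omega_b$. By telescoping,
$$\prod_NU_N\psi\approx\psi_\Omega:=\prod_N\hat Q_N\psi.$$
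Since $W_N$ is a contraction, Lemma 5.4 implies $W_N^*(m_N\otimes m_N)\approx m_N\otimes m_N$. Together with (10), this gives
$$F_A\psi_\Omega^2\approx\prod_N(\hat Q_N\otimes\hat Q_N)W_N\,\psi^2\approx\psi_\Omega^2.$$
The marginal of $\psi_\Omega$ on $A$ therefore has purity $\approx1$. Its marginals on the sets $B_N$ are pure by construction, which proves the claim for $\Omega_b$.

*Blue tiles.* Let $X$ be the tile of a blue cluster $\Omega'$. At most $C$ red clusters meet $\Omega'$. Let $X'$ be the union of their tiles, and let $\psi''$ be obtained from $\psi$ by applying the gates of all their necks. Then $\psi''$ and $\omega''$ agree on $X\cup X'$.

Put $Y=\Omega'\cap\{f>5\}$. We have
$$X\subset Y\subset Y^{+\ell}\subset\Omega'\subset X\cup X'.$$
Each gate acts either inside $Y$ or outside $\Omega'$. By (a), $Y$ is therefore $(\ell,\delta)$-decoupled in $\psi''$. So the marginal of $\psi''$ on $\Gamma\setminus X'$ is $\approx$ a product between $X$ and the remainder. This marginal is also $\approx$ pure, because the marginal on $X'$ is. By (P), the marginal on $X$ is $\approx$ pure.

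*Second layer.* For each tile $Z$, let $v_Z$ be a top eigenvector of the marginal of $\omega''$. Rotate $v_Z$ onto $|0\rangle_Z$, up to a phase, by a gate with $\|K\|=\arccos|\langle0|v_Z\rangle|$. The resulting state has $p\le\epsilon$.

Finally, $|Z|\le C\ell^2$, and $Z$ meets at most $C$ gates of the first layer. Hence $1-\omega''(|0\rangle\langle0|_Z)\le C\ell^2p(\omega)$. It follows that $1-|\langle0|v_Z\rangle|^2\le C\ell^2p(\omega)+\epsilon$, which gives the bound on $\|K\|$. ∎

## 6 Proofs of the main results

### 6.1 Short-range entanglement

We apply Proposition 5.1 at a geometric sequence of scales. After the first step the gates are exponentially close to the identity, so the circuits combine into a single quasi-local evolution.

*Proof of Theorem 2.4.* Let $\ell_k=(16\Lambda_1)^k\ell_0$ and $\omega_0=\omega$. We construct pure states $\omega_{k+1}$ by applying Proposition 5.1 to $\omega_k$ at scale $\ell_k$. We show inductively that, for suitable constants $c_0$ and $\ell_0$,
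$$p(\omega_{k+1})\le e^{-c_0\ell_k}.\tag{12}$$

The first $k$ circuits enlarge supports by at most $2\Lambda_1(\ell_0+\dots+\ell_{k-1})\le\ell_k/4$. Let $Y$ have diameter at most $\Lambda_1\ell_k$, and apply Proposition 4.2 to $\omega$ and $Y^{+\ell_k/4}$ at scale $\ell_k/2$. This shows that $\omega_k$ satisfies (a) with $\delta=Ce^{-c\ell_k}$, where the constants do not depend on $k$.

For $k=0$, Proposition 3.4 gives (b) with $s=C\ell_0^{\alpha/2}$. For $k\ge1$, each site has entropy at most $Cp(\omega_k)^{1/2}$ in $\omega_k$. By (12) for the previous step, a set of diameter at most $\Lambda_1\ell_k$ then has entropy at most $C\ell_k^2e^{-c_0\ell_{k-1}/2}$. This is at most $1$ if $\ell_0$ is large. Thus (b) holds with $s=C\ell_k^{\alpha/2}$ in all cases.

Proposition 5.1 now gives
$$p(\omega_{k+1})\le C\exp\big(C\ell_k^{\alpha/2}-c\ell_k\big).$$
We choose $c_0=c/2$, and then $\ell_0$ large. This proves (12).

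By (12), the gates of step $k$ have $\|K\|\le Ce^{-c\ell_k}$ and diameter at most $\Lambda_1\ell_k$. Number the layers $j=1,2,\dots$. Run layer $j$ during the interval $[1-2^{1-j},1-2^{-j}]$, with a continuous time profile of height at most $2^{j+1}$ that vanishes at the endpoints.

The resulting interaction $\Phi_t$ has terms of norm at most $C4^ke^{-c\ell_k}$ during step $k$, and each site lies in at most one term at any time. It therefore satisfies (2), and it extends continuously by $\Phi_1=0$. Such an interaction generates a strongly continuous family of automorphisms [NSY19]. The state at time $1$ is the weak-$*$ limit of the $\omega_k$, which is $\bigotimes_x|0\rangle$ by (12). ∎

*Proof of Corollary 2.6.* A gate $e^{iK}$ supported on $Z$ changes the entropy of any region by at most $C\|K\||Z|$, regardless of ancillas [VMV13]. It leaves $S(X)$ unchanged unless $Z$ meets both $X$ and $X^c$. Since the entropy of $X$ in $\omega_k$ tends to zero,
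$$S(X)\le C\sum_k\ell_k^2e^{-c\ell_k}\,\#\{x\in X:\operatorname{dist}(x,X^c)\le\Lambda_1\ell_k\}.$$
This proves item 1.

For item 2, perform only the first step, with $\ell_0=C\log(n/\epsilon)$. Then $p(\omega_1)\le\epsilon^2/(2n)$, and the claim follows from the union bound. ∎

### 6.2 Absence of topological codes

The last step is a two-colour information count, as in [CL26].

*Proof of Theorem 2.5.* Put $\ell=C_2\log n$ with $C_2$ large. Take $L\ge3$ to be a constant multiple of $\ell$, large enough for Proposition 4.2 to apply with $\Lambda'=\Lambda$.

Subtract a constant from $H$ so that its lowest eigenvalue is zero, and let $\psi$ be a corresponding eigenvector. Let $\eta=e^{-C\log^2n}$ be the error in the hypothesis. Then $\|POP-\omega(O)P\|\le2\eta\|O\|$ for the operators in question. Summing over the terms of $H$ gives $\|HP\|\le2nJ\eta$. So (G) holds if the constant in the theorem is large enough.

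Suppose that $P$ has two orthonormal vectors $\psi_0,\psi_1$ in its range. Let $\mathcal R$ be a qubit, and put
$$\Psi=(\psi_0\otimes|0\rangle+\psi_1\otimes|1\rangle)/\sqrt2.$$
Take the partition of Lemma 2.2 at scale $\ell$, and apply Proposition 4.2 to the $\ell$-components of $\Gamma_i$ one at a time. The marginal of $\Psi$ on $\Gamma_i$ and $\mathcal R$ is then within $Cne^{-c\ell}$ of a product between $\Gamma_i$ and $\mathcal R$.

The conditional entropy $S(\mathcal R|\Gamma_i)$ is continuous with a modulus that depends only on $\dim\mathcal R$ [AF04]. For $C_2$ large, it therefore exceeds $\frac12\log2$ for both $i=1$ and $i=2$. But $\Psi$ is pure, so $S(\mathcal R|\Gamma_1)=-S(\mathcal R|\Gamma_2)$. This is a contradiction. ∎

## 7 Discussion and outlook

Below dimension two there is a single gapped phase of quantum spin systems in the absence of symmetry. The dimension entered twice. It made the entropy of a region sublinear in its diameter, and it allowed the lattice to be divided into clusters that meet only along small separated necks. Consequently, spin models of anyons on fractals such as the carpet cannot retain topological order, finite-range interactions and a uniform gap at all system sizes.

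Several questions remain. We used the Assouad dimension, which controls all pairs of scales, and we do not know whether the bound $|B(x,r)|\le\kappa r^\alpha$ alone suffices. The Menger sponge has the covering property of Lemma 2.2 but dimension greater than two, so our entropy bound is not available there. We have also not treated fermions or symmetries, where Majorana chains and symmetry protected chains can run through the necks.

## Appendix A. Proof of the covering lemma

Let $M$ be a large integer and put $r=Ms$. Let $\mathcal Z$ be a maximal $s$-separated set, and let $\{x_i\}$ be a maximal $r$-separated set. For $\varrho=r+3sj$ with $0\le j<\lfloor M/3\rfloor$, the shells
$$\{y:\varrho-s<\operatorname{dist}(y,x_i)\le\varrho+2s\}$$
are disjoint subsets of $B(x_i,2r)$. Choose $\varrho=\varrho_i$ so that the shell contains at most $CM^{\alpha-1}$ points of $\mathcal Z$. Put
$$A_i=\{y:\varrho_i<\operatorname{dist}(y,x_i)\le\varrho_i+s\},\qquad\Gamma_2=\bigcup_iA_i,\qquad\Gamma_1=\Gamma\setminus\Gamma_2.$$

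Every point lies in some $B(x_i,\varrho_i)$, and an $s$-chain cannot leave this ball without entering $A_i$. So the $s$-components of $\Gamma_1$ have diameter at most $4r$.

Suppose that an $s$-chain in $\Gamma_2$ starts at $y$ and leaves $B(y,r)$. For $0\le j<\lfloor M/4\rfloor$, it contains a point whose distance from $y$ lies in $(4js,4js+s]$. These points are $3s$-separated, so their nearest points in $\mathcal Z$ are distinct. Each of these nearest points lies in the chosen shell of some $x_i\in B(y,3r)$, and there are at most $\kappa3^\alpha$ such $x_i$. Hence $\lfloor M/4\rfloor\le CM^{\alpha-1}$, which is false for large $M$. The lemma follows with $\Lambda=4M$. ∎

## Appendix B. Consequences of Uhlmann's theorem

In this appendix $Y$ is $(\ell,\delta)$-decoupled in a unit vector $\psi$, and $\chi\in\mathcal H_Y\otimes\mathcal H_Y'$ is a purification of $\rho_Y$.

**Lemma B.1.** *There are a finite-dimensional space $\mathcal K$, an isometry $V:\mathcal H_{Y^{+\ell}\setminus Y}\to\mathcal H_Y'\otimes\mathcal K$ and a unit vector $\zeta$ such that $\|V\psi-\chi\otimes\zeta\|\le\sqrt\delta$.*

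*Proof.* Let $\zeta$ be a copy of $\psi$, viewed as a purification of $\rho_O$ with purifying space $\mathcal K=\mathcal H_{Y^{+\ell}}$. Then $\psi$ purifies $\rho_{Y\cup O}$, and $\chi\otimes\zeta$ purifies $\rho_Y\otimes\rho_O$. By the Fuchs–van de Graaf inequality, the root fidelity of these two states is at least $1-\delta/2$. Uhlmann's theorem provides $V$. ∎

**Lemma B.2.** *Let $Q$ be a projection on $Y$ with $p=\langle\psi,Q\psi\rangle>0$. There is a self-adjoint $K$ supported in $Y^{+\ell}$ with*
$$\|K\|\le\arccos\sqrt p,\qquad\|e^{iK}\psi-p^{-1/2}Q\psi\|\le C\sqrt{\delta/p}.$$

*Proof.* We may assume $p<1$. Put $\theta=\arccos\sqrt p$ and
$$O_t=\frac{\sin((1-t)\theta)+\sin(t\theta)\,p^{-1/2}Q}{\sin\theta},\qquad0\le t\le1.$$
Then $\|O_t\|,\|\dot O_t\|\le Cp^{-1/2}$. The path $O_t\chi$ is the great circle arc from $\chi$ to $p^{-1/2}Q\chi$. Hence $\dot O_t\chi=iK_0O_t\chi$ for a self-adjoint $K_0$ of norm $\theta$.

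Let $K=V^*(K_0\otimes1)V$, with $V$ as in Lemma B.1. The isometry $V$ commutes with $O_t$ and $\dot O_t$, so
$$\|iKO_t\psi-\dot O_t\psi\|\le C\sqrt{\delta/p}.$$
Integrating the derivative of $e^{-itK}O_t\psi$ over $[0,1]$ gives the claim. ∎
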